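\documentclass[11pt]{article}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\mult}{\mathrm{mult}}
\DeclareMathOperator{\Br}{Br}
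\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Alt}{Alt}

\title{Weak approximation and the Hasse principle for homogeneous spaces with solvable, possibly non-reduced, stabilizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a global field of characteristic $p\geq0$ and $X$ a homogeneous space of a connected reductive $K$-group whose geometric stabilizer is a solvable group scheme. The stabilizer need not be finite, connected or reduced, and nothing is assumed about roots of unity. We prove that the Brauer--Manin obstruction is the only obstruction to the Hasse principle and to weak approximation for $X$. Finitely many Brauer classes suffice, and those of $p$-power order are algebraic. This follows from a more precise result on finite embedding problems with solvable kernel, in which one controls the ramification at every place and prescribes finitely many invariants of degree three.

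\noindent{\bf MSC classes:} 11E72, 14M17, 14G12, 14L15.\\
{\bf Keywords:} homogeneous space, weak approximation, Hasse principle, embedding problem.
\end{abstract}

\section{Introduction}
Let $K$ be a global field of characteristic $p\geq 0$. A homogeneous space of a connected reductive $K$-group may fail the Hasse principle, and it may have rational points without satisfying weak approximation. Following Colliot-Th\'el\`ene, one expects the Brauer--Manin obstruction to account for all such failures. Over number fields, Borovoi \cite{Bor96} proved this for connected stabilizers, and for abelian stabilizers in simply connected groups. For finite stabilizers the expectation contains the inverse Galois problem, so it is natural to begin with solvable groups.

Extending a theorem of Neukirch \cite{Neu}, Lucchini Arteche \cite{LA14} proved weak approximation for $G\backslash G'$, with $G'$ semisimple simply connected and $G$ finite solvable, under two hypotheses: the order of $G$ is prime to $p$, and it is prime to the number of roots of unity in a splitting field of $G$. His Th\'eor\`eme 8 also makes the auxiliary ramification cyclic and confines it to places split in a given field. Over number fields the second hypothesis has since been replaced by the Brauer--Manin condition, by Harpaz and Wittenberg \cite{HW} for supersolvable groups and by Demeio \cite{Dem} for all solvable groups. The reductions of \cite{LA15,DLA} then cover stabilizers with solvable group of components. For $p>0$, Demarche and Harari \cite{DH} treat connected reductive stabilizers, and \DJ onlagi\'c \cite{Don} treats commutative ambient groups.

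In positive characteristic, dropping the first hypothesis brings in non-reduced groups. They arise even from \'etale stabilizers, as one sees by writing $G\backslash\mathrm{PGL}_p$ as a homogeneous space of $\mathrm{SL}_p$. They also produce obstructions of order $p$. The aim of this text is to remove both hypotheses, for all solvable group schemes.

\begin{thm}[Consequence of Theorem \ref{main}]\label{intro}
Let $K$ be a global field of characteristic $p\geq0$ and let $X$ be a homogeneous space of a connected reductive $K$-group, with geometric stabilizer $\bar G$. Assume that the group scheme $\bar G$ is solvable or, more generally, that its derived series ends in a smooth connected semisimple group. Then there is a finite subgroup $B\subset\Br X$ with the following properties.
\begin{itemize}
\item[(a)] For almost all $v$, every element of $B$ vanishes on $X(K_v)$.
\item[(b)] If $p>0$, the elements of $B$ of $p$-power order vanish over a separable closure of $K$.
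\item[(c)] The closure of $X(K)$ in $\prod_vX(K_v)$ is the set of families orthogonal to $B$.
\end{itemize}
In particular, if $X(K)\neq\emptyset$, then $X$ satisfies weak approximation away from a finite set of places.
\end{thm}

\begin{cor}\label{constant}
If moreover $p>0$ and the homogeneous space $X$ is defined over the constant field of $K$, then $X$ satisfies weak approximation over $K$.
\end{cor}

For $p=0$, Theorem \ref{intro} is known by the work cited above, although our proof does not use \cite{HW} or \cite{Dem}. Its interest lies in characteristic $p$, where it covers non-commutative non-reduced stabilizers, as well as disconnected stabilizers of positive dimension whose number of components is divisible by $p$.

The $p$-primary part of $B$ cannot be omitted. Let $\Delta\cong(\Z/p)^2$ be a Galois group over $K$ which is the decomposition group of some place $v$, and let $G$ be the Cartier dual of the augmentation ideal $I\subset(\Z/p^2)[\Delta]$. The class $p\in H^1(\Delta,I)=\Z/p^2$ vanishes at almost all places but not at $v$. Hence $G\backslash\mathrm{SL}_N$ fails weak approximation, although $G(\bar K)=1$. Note that solvability is meant here in the sense of group schemes. We do not treat non-solvable infinitesimal stabilizers, nor non-solvable groups of components.

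\medskip
Let us explain the cohomological content of the proof. We first reduce to a stabilizer which is an extension of a finite \'etale group $G$ by a torus. The main point is that a generic twist by an infinitesimal group removes, over the separable closure, the characters which are not invariant under that group. A rational point then amounts to a solution $y$ of an embedding problem with kernel $G$, together with a point of a gerbe under the torus twisted by $y$. Such a point exists if $y$ lifts locally everywhere and finitely many invariants of $y$, attached to cohomology classes of degree three, vanish. To obtain local lifts we make all auxiliary ramification cyclic, including the wild ramification, and we require the wild characters to kill a given finitely generated group. Theorem \ref{main} provides such a solution $y$ with vanishing invariants.

Several ideas come from earlier work. Cyclic ramification goes back to Scholz, Reichardt and Shafarevich (cf.\ \cite[Chapter IX]{NSW}). Running the induction from the top quotient of $G$ is the strategy of \cite{HW}. Demeio \cite{Dem} showed that the obstruction on the fibres is governed by classes of degree three, and killed it on grids of primes with a combinatorial principle of Smith. Our tame step follows the same plan, using character sums. The invariants are arithmetic Chern--Simons invariants in the sense of Kim \cite{Kim}. Lemma \ref{level} is related to the description of Brauer classes by central extensions in \cite{LS}.

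Section \ref{prelim} introduces the embedding problems and constructs cohomology classes for abelian kernels. Section \ref{approx} contains the statement and proof of the main theorem. In Section \ref{hasse} we apply it to homogeneous spaces.

\paragraph*{Notation}
We write $K^s\subset\bar K$ for a separable and an algebraic closure, $\Gamma_F$ for the absolute Galois group of a field $F$, and $\Gamma=\Gamma_K$, $\Gamma_v=\Gamma_{K_v}$. The largest quotient of $\Gamma$ unramified outside $\Sigma$ is $\pi_\Sigma$. For places, ``split'' means completely split. We put $\ee(t)=\exp(2\pi it)$. Cochains are continuous and normalized. A \emph{trivialization} of a cocycle $\omega$ is a cochain $c$ with $dc=\omega$, taken up to coboundaries.

Let $\mu$ be the group of roots of unity and $\nu=\bar K^*/K^{s*}$. Thus $\nu=0$ if $p=0$. Otherwise the invariants of $\nu$ over $F$ are $\nu(F)=F^*\otimes\Q_p/\Z_p$. The complex
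\[\T=\mu\oplus\nu[-1]\]
is a subcomplex of the resolution $[\bar K^*\to\nu]$ of $K^{s*}$, with uniquely divisible quotient. We use the same notation over $K_v$. For $F$ local or global, $H^2(F,\T)=\Br F$ and $H^3(F,\T)=0$. An $i$-cochain in $\T$ has a \emph{tame} component, which is an $i$-cochain in $\mu$, and a \emph{wild} component, which is an $(i-1)$-cochain in $\nu$.

Given homomorphisms $\Pi_j\to\Pi$, the relative group $H^i(\Pi,\{\Pi_j\};-)$ classifies cocycles on $\Pi$ with a trivialization on each $\Pi_j$. It is functorial for diagrams commuting up to specified conjugations.

We use Poitou--Tate duality for finite commutative group schemes $A$ of any order, in flat cohomology \cite{Milne,CesPT}. Writing $\hat A$ for the Cartier dual, it comprises local duality, the duality of $\Sha^2(K,A)$ with $\Sha^1(K,\hat A)$, and the fact that the images of $H^1(K,A)$ and $H^1(K,\hat A)$ in the restricted products are exact annihilators of each other. If $A$ is \'etale, the complex $\Hom(A,\T)$ computes the cohomology of $\hat A$, and we also denote it by $\hat A$.

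\section{Preliminaries}\label{prelim}
Suppose for a moment that $p>0$. For $\chi:\Gamma_v\to\Z_p$ and $f\in\nu(K_v)$, put $\chi(f)=\inv_v(\chi\cup f)$. Up to sign, this is evaluation of $\chi$ through the reciprocity map. Let $U\subset K^*$ be finitely generated, and let $\Lambda$ be the image of $U\otimes\Q_p/\Z_p$ in $\nu$. Then
\begin{equation}\label{separate}
\text{for every $f\in\nu(K_v)\smallsetminus\Lambda$ there is a $\chi$ with $\chi(\Lambda)=0$ and $\chi(f)\neq0$.}
\end{equation}
Indeed, we may assume $U$ saturated in $K^*$. As $K_v/K$ is separable, $U/p$ injects into $K_v^*/p$. So $U\otimes\Z_p$ is a direct factor of the pro-$p$ completion of $K_v^*$, which is $\Z_p^{\mathbb N}$. Separability also shows that $\nu$ injects into its local analogue.

\begin{defi}
A \emph{marked embedding problem} $(E,\omega)$ is an extension of finite groups
\[1\to G\to E\to\Delta=\Gal(L/K)\to1\]
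with a finite family $\omega=(\omega_1,\dots,\omega_r)$ in $Z^3(E,\D)$, where $\D=\mu_m\oplus\Lambda[-1]\subset\T$. Here $\Lambda$ is the image of $U\otimes\Q_p/\Z_p$ for a finitely generated Galois-stable group $U\subset L^*$ ($\Lambda=0$ if $p=0$). We fix an integer $n$, invertible in $K$ and divisible by the prime-to-$p$ part of $2|G|$. We require that $m$ be invertible in $K$, that $n^2\mid m$, that $m/n^2$ kill the tame components of the $\omega_i$, and that $\mu_{m^2n}\subset L$.
\end{defi}

We call $(L,m,\Lambda)$ the \emph{level}. One can raise the level, keeping $n$ fixed, without changing the group $\cE=E\times_\Delta\Gamma$. This group contains $G\times\Gamma_L$.

A \emph{global point} is a homomorphism $y:\Gamma\to E$ over $\Delta$ with trivializations $c=(c_i)$ of the $y^*\omega_i$ in $\T$. \emph{Local points} $(x_v,c_v)$ are defined in the same way, and we often denote them by $x_v$. The group $G$ acts on points by conjugation, through the usual homotopy on cochains.

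\begin{defi}\label{admissible}
A place is \emph{good} if it is finite, prime to $m$ and unramified in $L$, and if $U$ consists of units above it. A local point at a good place $v$ is \emph{admissible} if $x_v$ factors through one of the following maps $\chi:\Gamma_v\to C$, and $c_v$ is pulled back from a trivialization on $C$ with values in $\D$.
\begin{itemize}
\item \emph{Unramified:} $C=\hat\Z$ is the unramified quotient.
\item \emph{Tame:} $v$ splits in $L$, $C=\Z/mn$, the character $\chi$ is surjective on inertia, and $x_v=g^\chi$ with $g\in G$ of order prime to $p$.
\item \emph{Wild:} $p>0$, $v$ splits in $L$, $C=\Z_p$, $\chi(\Lambda)=0$, and $x_v=g^\chi$ with $g\in G$ of $p$-power order.
\end{itemize}
An \emph{adelic point} is a family of local points, almost all admissible and unramified.
\end{defi}

In each case, if $C_0$ is the image of $C$ in $E$, then
\begin{equation}\label{canonical}
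H^3(C_0,\D)\to H^3(C,\D)\quad\text{and}\quad H^2(C,\D)\to\Br K_v\quad\text{are zero.}
\end{equation}
In the tame case, the first map is a multiple of $mn/|C_0|$, hence of $m$, and the second vanishes because $\mu_{m^2n}\subset K_v$. In the other cases $C$ has cohomological dimension one, and one uses that $U$ consists of units, or that $\chi(\Lambda)=0$. So admissible trivializations exist and are determined by $x_v$ and $\chi$. A point which is admissible for a higher level is admissible.

For $j\in\Z^r$ write $j\cdot\omega=\sum j_i\omega_i$. A \emph{Brauer class} of $(E,\omega)$ is a pair $b=(j,\eta)$, where $\eta$ is a trivialization of $j\cdot\omega$ on $\cE$ with values in $\T$. The classes with $j=0$ form $H^2(\cE,\T)$, and those coming from $\Br K$ are called constant. Put
\[b(x_v)=\inv_v(j\cdot c_v-x_v^*\eta).\]
This is invariant under conjugation. By \eqref{canonical}, $b$ vanishes on all points which are admissible for a high enough level. So $\sum_vb(x_v)$ is a finite sum for any adelic point $x$, and it is zero if $x$ is global. We let $B(E,\omega)$ be the group of Brauer classes which, at almost every place, vanish on all admissible points of the given level.

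\begin{lem}\label{level}
Suppose that there is an adelic point. Then every element of $B(E,\omega)$ has the form $(j,\eta_0+\gamma)$ with $\eta_0\in C^2(E,\D)$ and $\gamma\in C^2(\Gamma,\T)$. In particular $B(E,\omega)$ is finitely generated modulo constants.
\end{lem}

\begin{proof}
Let $b=(j,\eta)\in B(E,\omega)$, and let $\eta^t$ and $\eta^w$ be the components of $\eta$. The cochain $(m/n^2)\eta^t$ is a cocycle. As $n$ kills $H^1(G,\mu)$ and $H^2(G,\mu)$, the class of $m\eta^t$ comes from $H^2(K,\mu)$. This constant class vanishes at the real places, since there are local points and $n$ is then even. It is therefore divisible by $m$. Subtracting a constant cocycle and a coboundary, we may assume that $\eta^t$ takes values in $\mu_m$.

Let $g\in G$ have order prime to $p$, and let $\phi\in\Gamma_L$. By Chebotarev's theorem, infinitely many $v$ have Frobenius $\phi$ in a finite quotient through which $\eta$ factors. At a tame point $g^\chi$ over such a place, $j\cdot c_v-x_v^*\eta$ is inflated from $\Z/mn\times\hat\Z$. By \eqref{canonical} and local duality, its tame component is trivial over $K_v$ only if its commutator is trivial. Hence
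\begin{equation}\label{commute}
\eta^t(g,\phi)=\eta^t(\phi,g).
\end{equation}
Now let $g$ have $p$-power order, and let $v$ split in a large field. At a wild point $g^\chi$ the value of $b$ is $\pm\chi(f)$, where $f\in\nu$ is independent of $\chi$ and congruent to $\eta^w(g)$ modulo $\Lambda$. By \eqref{separate}, $\eta^w(g)\in\Lambda$. So the $1$-cocycle $\eta^w\bmod\Lambda$ vanishes on $G$ and is inflated from $\Gamma$.

After subtracting a cochain on $\Gamma$, we see that $\eta$ is a $2$-cocycle of the complex
\[Q=C^\bullet(\cE,\D)\big/\bigl(C^\bullet(E,\D)+C^\bullet(\Gamma,\D)\bigr).\]
The two subcomplexes meet in $C^\bullet(\Delta,\D)$. By Hochschild--Serre, $Q$ computes the hypercohomology of $\Delta$ in the analogous complex for the product $G\times\Gamma_L$. For a module $W$, the K\"unneth formula shows that the latter has no cohomology in degree $\leq1$. In degree $2$ it has cohomology $\Hom(G^\ab\otimes\Gamma_L^\ab,W)$, detected by commutators. Thus $H^2(Q)$ injects into $\Hom(G^\ab\otimes\Gamma_L^\ab,\mu_m)$, and $\eta$ has class zero by \eqref{commute}. This is the first assertion. For the second, the classes of this form with $j=0$ come, modulo constants, from the finite group $H^3(\Delta,E;\D)$.
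\end{proof}

The next statement is a form of Harari's formal lemma \cite{Har}.

\begin{lem}\label{formal}
Let $B'$ be a finitely generated group of Brauer classes. Let $\mathcal A_v$ be sets of local points on which $B'$ takes values of bounded order, for instance the sets of admissible points. Let $x$ be an adelic point orthogonal to the elements of $B'$ which vanish on $\mathcal A_v$ for almost all $v$. Then $x$ becomes orthogonal to $B'$ after replacing finitely many $x_v$, outside any given finite set, by elements of $\mathcal A_v$.
\end{lem}

\begin{proof}
Consider the characters of $B'$ given by a point of $\mathcal A_v$ for infinitely many $v$. They generate a finite group $W$, and $x$ is orthogonal to the annihilator of $W$. So the negative of the character defined by $x$ is a sum of such characters. Realize these at distinct places where $x_v$ contributes zero.
\end{proof}

\medskip
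For the rest of this section, $A\neq0$ is a finite $\Gamma$-module of prime exponent. Let $(M,m',\Lambda')$ be an auxiliary level, with complex $\D'$, such that $M$ splits $A$. Put $\Delta'=\Gal(M/K)$ and $\Pi=A\rtimes\Delta'$, and let $\iota\in Z^1(\Pi,A)$ be the projection. Let $\Sigma$ be a non-empty finite set of places containing those which are not good for this level. We take the level high enough, and then $\Sigma$ large enough, for any finite list of classes and relations to be defined over them.

If a $3$-cocycle on $\pi_\Sigma$ with values in $\D'$ has trivializations $s_v$ for $v\in\Sigma$, its \emph{trace} is
\[\sum_v\inv_v(s_v-\gamma).\]
Here $\gamma$ is a trivialization on $\Gamma$ in $\T$, and $s_v$ is the unramified admissible trivialization for $v\notin\Sigma$. Up to sign, this is the trace map of cohomology with compact support.

Let $P$ be a finite set of places outside $\Sigma$ and split in $M$, with a chosen place of $M$ above each. A \emph{framed class} is an element $a\in H^1(\pi_{\Sigma\cup P},\{\Gamma_v\}_{v\in\Sigma};A)$. It defines a map to $\Pi$ which sends $\Gamma_v$ to $\Delta'$ for $v\in\Sigma$, up to a specified conjugation, and to $A$ for $v\in P$. It is \emph{admissible} if for each $v\in P$ we are given an expression $a_v=\chi h$, with $h\in A$ and $\chi$ tame or wild as in Definition \ref{admissible}. For $\Omega\in H^3(\Pi,\Delta';\D')$ we then put
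\[\CS_\Omega(a)=\tr(a^*\Omega),\]
using the framing on $\Sigma$ and the admissible trivializations on $P$. This is additive in $\Omega$.

When $A$ has exponent $\ell\neq p$, commutators identify $H^2(A,\mu)$ with the module $\Alt$ of alternating forms $A\times A\to\mu_\ell$.

\begin{lem}\label{linear}
(a) If $\theta\in H^2(K,\hat A)$ is non-zero and $\Sigma$ is large, there is a framed class $a$ with $P=\emptyset$ and $\CS_{\theta\cup\iota}(a)\neq0$.

(b) If $A$ has exponent $\ell\neq p$, every $F\in\Alt^\Gamma$ is the restriction of a class $b_F\in H^2(A\rtimes\Gamma,\mu)$ which is trivial on $\Gamma$.
\end{lem}

\begin{proof}
We have $\CS_{\theta\cup\iota}(a)=\tr(\theta\cup a)$. So (a) is the Artin--Verdier duality between $H^2(\mathcal O_{K,\Sigma},\hat A)$ and $H^1_c(\mathcal O_{K,\Sigma},A)$ \cite[II.3 and III.8]{Milne}. It follows that $\theta\mapsto\theta\cup\iota$ embeds $H^2(K,\hat A)$ in $H^3(A\rtimes\Gamma,\T)$. In the Hochschild--Serre spectral sequence, this says that $d_2:\Alt^\Gamma\to H^2(K,\hat A)$ is zero. The differentials to the bottom row vanish since the extension is split, and (b) follows.
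\end{proof}

Assume now that $A$ has exponent $\ell\neq p$, that $\ell\mid n$, and that the $b_F$ come from $H^2(\Pi,\Delta';\mu_{m'})$. Put $\mathcal H=H^3(\Pi,\{\Delta',A\};\mu_{m'})$. For $\Omega\in\mathcal H$, the trivialization on $A$ defines $\CS_\Omega(a)$ for \emph{every} framed class. By \eqref{canonical}, this agrees with the previous definition on admissible classes. The Hochschild--Serre spectral sequence over the pair $(\Delta',1)$ gives an exact sequence, natural in $A$,
\[0\to H^2(\Delta',\hat A)\xrightarrow{\ \cup\iota\ }\mathcal H\to Z^1(\Delta',H^2(A,\mu_{m'})).\]
Taking commutators, $\Omega$ defines a cocycle $u=u_\Omega\in Z^1(\Delta',\Alt)$. Apply the same sequence to $A\times A$. The classes $\Omega(\iota_1+\iota_2)-\Omega(\iota_1)-\Omega(\iota_2)$ and $\pm u\cup\iota_1\cup\iota_2$ have the same image on the right, and both vanish on each factor $A$. They are therefore equal, and
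\begin{equation}\label{polar}
\CS_\Omega(a+a')-\CS_\Omega(a)-\CS_\Omega(a')=\pm\tr(u\cup a\cup a').
\end{equation}
On the right, $u$ is framed on $P$ by the chosen places of $M$. The sign is universal, and the expression is bilinear in $(a,a')$.

\begin{pro}\label{tame}
Let $a^0\in H^1(K,A)$ be ramified outside $\Sigma$ only at places split in $M$, and assume that $\sum_{v\in\Sigma}b_F(a^0_v)=0$ for all $F\in\Alt^\Gamma$. For every $\varepsilon>0$ there is a non-empty finite family $\mathcal F$ of framed classes with the following properties.
\begin{itemize}
\item[(a)] Each $a\in\mathcal F$ ramifies exactly at distinct places $v_h$, indexed by $h\in A\smallsetminus\{0\}$, with inertia image $\langle h\rangle$. Wherever $a^0+a$ ramifies outside $\Sigma$, it is cyclic and totally ramified.
\item[(b)] $\CS_{\theta\cup\iota}(a)=0$ for all $a\in\mathcal F$ and $\theta\in H^2(\Delta',\hat A)$.
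\item[(c)] If $\Omega\in\mathcal H$ and $u_\Omega$ is not a coboundary, the average of $\ee(\CS_\Omega(a))$ over $\mathcal F$ has absolute value at most $\varepsilon$.
\end{itemize}
\end{pro}

\begin{proof}
Fix a generator of $\mu_\ell$, and identify $\mu_\ell$, $\F_\ell$ and $\frac1\ell\Z/\Z$. Let $\kappa:\Delta'\to\F_\ell^*$ be the cyclotomic character. For $\pi\in M^*$, let $(\pi):\Gamma_M\to\F_\ell$ be the Kummer character and $[\pi,w]$ its value on the Frobenius at $w$. For $\sigma\in\Delta'$ we have $\sigma_*(\pi)=\kappa(\sigma)^{-1}(\sigma\pi)$.

Call $\pi$ a \emph{prime} if it is a local $\ell$-th power above $\Sigma$, and its divisor outside $\Sigma$ is a single place $w$, split over $K$. By class field theory and Chebotarev's theorem, there are primes with infinitely many different $w$ and with prescribed symbols at any finite set of places outside $\Sigma$. For two primes with distinct places, reciprocity gives $[\pi,w']=[\pi',w]$.

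\paragraph*{Step 1: The family} Below, $h$ and $k$ run over $A\smallsetminus\{0\}$. We consider the classes
\[a=\sum_ha_h,\qquad a_h=\cores_{M/K}\bigl((\pi_h)h\bigr),\]
where $\pi_h$ is a prime with place $w_h$. They are framed by choosing $\ell$-th roots of each prime above $\Sigma$. Above each place outside $\Sigma$ where $a^0$ ramifies, fix a place $w$ of $M$ and a Frobenius lift. Require $[\pi_h,w]=-1$ if $a^0$ takes the value $h$ on this lift, and require all other symbols $[\pi_k,\sigma w]$ to be zero. Then $a^0+a$ kills the lift, so it is cyclic and totally ramified at $w$.

Order the elements $h$ and fix a large integer $N$. Choose successively finite sets $Y_h$ of primes satisfying these requirements, all above distinct places of $K$ where $a^0$ is unramified. The first set has $N$ elements. Each later set has exactly $N$ elements for each possible vector of symbols at the conjugates of the places of the earlier sets. We average over $(\pi_h)\in\prod Y_h$.

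Let $\varphi_h\in A/\langle h\rangle$ be the value of $a^0+a$ on the Frobenius at $w_h$. Let $\mathcal F$ be the subfamily on which all $\varphi_h$ vanish. It satisfies (a). By the projection formula, $\tr(\theta\cup a_h)$ is a trace over $M$ against the restriction of $\theta$, trivialized above $P$. This restriction is pulled back from a relative $H^2$ of trivial groups, so it is zero. This proves (b).

\paragraph*{Step 2: The mixed terms} Fix $h\neq k$ and put $\lambda_\sigma=[\pi_h,\sigma w_k]=[\sigma\pi_k,w_h]$. The contribution of $a_k$ to $\varphi_h$ is $\sum_\sigma\kappa(\sigma)^{-1}\lambda_\sigma\,\sigma k$. That of $a_h$ to $\varphi_k$ is $\sum_\sigma\lambda_\sigma\,\sigma^{-1}h$.

We compute $\tr(u\cup a_h\cup a_k)$ over $M$ by the projection formula. The torsor defined by $u$ has a point $t$ over $M$ with $\sigma t=t+u_\sigma$. Its framing is $t$ at a chosen place $w$, hence $t+u_\sigma$ at $\sigma w$. The restriction of the framed class $u$ is thus the boundary of the family of local sections $(u_\sigma)$. So the trace is, up to sign, the sum over the places $\sigma w_h$ and $\sigma w_k$ of the invariants of $u_\sigma((\pi_h)h\cup a_k)$. The places $\sigma w_h$ contribute nothing: $u_1=0$, and for $\sigma\neq1$ both classes are unramified. The places $\sigma w_k$ give
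\[\tr(u\cup a_h\cup a_k)=\pm\sum_\sigma\kappa(\sigma)^{-1}\lambda_\sigma\,u_\sigma(h,\sigma k).\]

Let $f=(f_h)$ be a family of linear forms $f_h:A/\langle h\rangle\to\F_\ell$. By \eqref{polar}, the function
\[\Psi=\sum_hf_h(\varphi_h)+\CS_\Omega(a)\]
is a sum of functions of a single prime and, for each pair $\{h,k\}$, of the term
\begin{equation}\label{mixed}
\sum_\sigma\kappa(\sigma)^{-1}\lambda_\sigma\Bigl(f_h(\sigma k)+\kappa(\sigma)f_k(\sigma^{-1}h)\pm u_\sigma(h,\sigma k)\Bigr).
\end{equation}
This formula holds for either ordering of the pair.

\paragraph*{Step 3: Averaging} Suppose that a coefficient in \eqref{mixed} is non-zero, and let $h$ precede $k$. By the choice of $Y_k$, the matrix on $Y_h\times Y_k$ obtained by applying $\ee$ to \eqref{mixed} has orthogonal rows. Fixing the other primes and using Cauchy--Schwarz, we find that the average of $\ee(\Psi)$ has absolute value at most $N^{-1/2}$.

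Suppose instead that all coefficients vanish. Taking $\sigma=1$ shows that $F(h,\cdot)=f_h$ defines an alternating bilinear form $F$. For general $\sigma$, the forms $\sigma F-F$ and $\pm u_\sigma$ then agree on $(h,\sigma k)$ whenever $h\neq k$. They are equal, by bilinearity if $|A|>2$ and trivially otherwise. So $u$ is a coboundary. If $\Omega=0$, then $F$ is invariant. In that case the tame symbol gives $b_F(a^0+a)=\pm F(h,\varphi_h)$ at $w_h$, with a universal sign. The value is zero at the other places outside $\Sigma$, and the sum over $\Sigma$ is zero by hypothesis. Reciprocity therefore gives $\Psi=0$ identically.

The indicator function of $\mathcal F$ is the average of $\ee(\sum f_h(\varphi_h))$ over the $d$ possible families $f$. Taking $\Omega=0$, we see that $\mathcal F$ has density at least $1/d-N^{-1/2}$. For $\Omega$ as in (c), the average over $\mathcal F$ is then bounded by $N^{-1/2}/(1/d-N^{-1/2})$. It remains to take $N$ large.
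\end{proof}

Assume finally that $A$ has exponent $p$. Take $\Sigma$ so large that the $\Sigma$-integers of $M$ form a principal ring. Let $P$ consist of distinct split places $v_h$, for $h\in A\smallsetminus\{0\}$, with chosen places $w_h$ of $M$. Let $Y_h$ now denote the group of characters $\Gamma_M\to\Z_p$ which are unramified outside $w_h$ and trivial at all other places above $\Sigma\cup P$. By class field theory, restriction to $w_h$ identifies $Y_h$ with the group of continuous maps $M_{w_h}^*\to\Z_p$ which are homomorphisms trivial on the $(\Sigma\cup P)$-units. In particular $Y_h/p$ is infinite and embeds in $\Hom(M_{w_h}^*,\F_p)$. For $\chi=(\chi_h)\in Y=\prod Y_h$ we obtain an admissible framed class
\[a_\chi=\sum_h\cores_{M/K}(\chi_hh).\]
It depends additively on $\chi$ and equals $\chi_hh$ at $v_h$.

\begin{pro}\label{wild}
Let $\Omega\in H^3(\Pi,\Delta';\D')=H^2(\Pi,\Delta';\Lambda')$, and let $u:A\times A\to\Lambda'$ be the commutator form of its restriction to $A$. Then
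\[\langle\chi,\chi'\rangle=\CS_\Omega(a_{\chi+\chi'})-\CS_\Omega(a_\chi)-\CS_\Omega(a_{\chi'})\]
is a bilinear form on $Y/p$. It is zero if $u=0$, and has infinite rank otherwise.
\end{pro}

\begin{proof}
As for \eqref{polar}, we have $\Omega(\iota_1+\iota_2)-\Omega(\iota_1)-\Omega(\iota_2)=\pm u(\iota_1\cup\iota_2)$. At $v_h$, all trivializations in $\Lambda'$ pulled back from $\Z_p^2$ by $(\chi_h,\chi'_h)$ agree, because both characters kill $\Lambda'$. Zero is one of them, since $u(h,h)=0$. Hence $\langle\chi,\chi'\rangle=\pm\tr u(a_\chi\cup a_{\chi'})$, with zero trivializations on $P$. This is bilinear.

Suppose $u(h,k)\neq0$, and let $\chi\in Y_h\smallsetminus pY_h$. It is enough to find $\chi'\in Y_k$ with $\langle\chi,\chi'\rangle\neq0$. For $f\in\Lambda'$, the class $\chi\cup f\in\Br M$ is everywhere locally trivial, hence zero. By corestriction, the $1$-cocycle $u(a_\chi,\cdot)$ equals $d\phi$ for some $\phi\in\Hom(A,\nu)$. For $\gamma\in\Gamma_M$ this reads
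\[\gamma(\phi(k))-\phi(k)=u(a_\chi(\gamma),k).\]
The right side is zero on the decomposition group of $w_k$, but not on that of $w_h$. Thus $\phi(k)$ lies in $\nu(M_{w_k})$ but not in $\nu(M)$.

Choose a finite set $\Sigma'\supset\Sigma\cup P$ outside which the values of $\phi$ are unramified and represented by units. By \eqref{separate} over $M$, there is a character $\chi':M_{w_k}^*\to\Z_p$ which kills the $\Sigma'$-units and has $\chi'(\phi(k))\neq0$. It extends to an element of $Y_k$ which is trivial at all other places above $\Sigma'$. Compute the trace with the global trivialization $\phi\cup a_{\chi'}$. The places outside $\Sigma'$ contribute nothing, because all the data are unramified there. The places of $\Sigma'\smallsetminus\{v_k\}$ contribute nothing, because $a_{\chi'}$ is trivial there. The place $v_k$ contributes $\pm\chi'(\phi(k))\neq0$.
\end{proof}

\section{Weak approximation for solvable embedding problems}\label{approx}
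We can now state the main result.

\begin{thm}\label{main}
Let $K$ be a global field and $(E,\omega)$ a marked embedding problem with solvable kernel $G$. Let $x$ be an adelic point orthogonal to $B(E,\omega)$, and let $S$ be a finite set of places outside which $x$ is admissible. Then there is a global point $(y,c)$, with $y:\Gamma\to E$ surjective, such that
\begin{itemize}
\item[(i)] at every $v\in S$, it is conjugate to $(x_v,c_v)$;
\item[(ii)] at every $v\notin S$, it is admissible.
\end{itemize}
In particular, for $v\notin S$ the group $y(\Gamma_v)$ is cyclic, and $v$ splits in $L$ if $y$ ramifies at $v$.
\end{thm}

\begin{rem}
This contains \cite[Th\'eor\`eme 8]{LA14}. Suppose that $G$ is split by $K'$, and that $|G|$ is prime to $p$ and to the number of roots of unity of $K'$. Take $L/K'$ cyclotomic and large, $E=G\rtimes\Delta$, $r=0$ and $\Lambda=0$. For each prime $\ell$ dividing $|G|$, some element of $\Gal(L/K')$ acts on the $\ell$-parts of $H^1(G,\mu)$ and $H^2(G,\mu)$ by a scalar $\not\equiv1\bmod\ell$. Hence $H^2(G,\mu)^\Gamma$ and $H^1(\Delta,H^1(G,\mu))$ vanish. By Lemma \ref{level}, $B(E,\omega)$ consists of constants.
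\end{rem}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $|G|$. If $G=1$, choose trivializations $\eta_i$ of the $\omega_i$ on $\Gamma$. They define elements of $B(E,\omega)$. By orthogonality, the families $(c_{v,i}-\eta_i)_v$ come from $\Br K$, so $x$ is global. We now assume $G\neq1$.

\paragraph*{Step 1: Setting up the induction} Choose $N\subset G$, normal in $E$, such that $A=G/N$ is non-zero and abelian of prime exponent. Put $\bar E=E/N$ and $\bar\cE=\cE/N$.

We may enlarge $S$. We may also replace finitely many $x_v$ by other admissible points, at places outside $S$ and outside the finite set where $B(E,\omega)$ can be non-zero on admissible points. By Lemma \ref{formal}, we can thus make $x$ orthogonal to any given finite set of Brauer classes. We can also arrange that each element of $G$ is the Frobenius of an unramified $x_v$ with $v\in S$. Then any solution of $\bar E$ agreeing with $x$ on $S$ is surjective.

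Let $R$ be the group of pairs $\beta=(j,\eta_0)\in\Z^r\times C^2(E,\D)$ such that
\[\bar\omega_\beta=j\cdot\omega-d\eta_0\]
is inflated from $\bar E$, where $\eta_0$ is taken modulo $C^2(\bar E,\D)+dC^1(E,\D)$. It is finitely generated, as $H^3(\bar E,E;\D)$ is finite. A \emph{partial solution} $z$ consists of a solution $\bar y:\Gamma\to\bar E$ and an adelic point $x'$ lifting it. Choose $\gamma$ with $d\gamma=\bar y^*\bar\omega_\beta$ and put
\[\Phi_\beta(z)=\sum_v\inv_v(j\cdot c'_v-x_v'^*\eta_0-\gamma).\]
This defines a character $\Phi(z)$ of $R$.

It suffices to find $z$ satisfying (i) and (ii) with $\Phi(z)=0$. Indeed, $\bar y$ then makes $E\to\bar E$ a marked embedding problem with kernel $N$. By Lemma \ref{level}, the point $x'$ is orthogonal to the group $B$ of this new problem. Its admissible points are admissible for the old problem. So the induction hypothesis, applied with a large set containing $S$, gives the result.

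Let $R_0\subset R$ be the subgroup of finite index on which $\bar\omega_\beta$ vanishes in $H^3(\bar\cE,\T)$. For $\beta\in R_0$ write $\bar\omega_\beta=d\bar\eta$. Then $\Phi_\beta(z)$ is the pairing of $x'$ with the Brauer class $(j,\eta_0+\bar\eta)$. Make $x$ orthogonal to these classes, for $\beta$ in a finite generating set. Fix a higher level on whose admissible points they vanish, and enlarge $S$ so that $x$ is admissible for this level outside $S$. Call $z$ \emph{suitable} if it satisfies (i), and satisfies (ii) for the higher level. Then $\Phi(z)$ vanishes on $R_0$ for every suitable $z$. All auxiliary levels below are at least this high.

\paragraph*{Step 2: Construction of a suitable partial solution} We first show that $\bar\cE\to\Gamma$ splits. If $A$ has exponent $p$, then $H^2(K,A)=0$. Otherwise the extension is given by a cocycle $o$ whose class lies in $\Sha^2(K,A)$, and $o=ds$ on $\bar\cE$. For $\xi\in\Sha^1(K,\hat A)$ choose $\gamma$ on $\Gamma$ with $d\gamma=\xi\cup o$. The pairing of $x$ with the Brauer class $\xi\cup s+\gamma$ is, by definition and up to sign, the Poitou--Tate pairing of $\xi$ and $o$. We may assume that it vanishes for all $\xi$, so $o$ is trivial.

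Write $\bar\cE=A\rtimes\Gamma$, and let $\bar x_v\in H^1(K_v,A)$ be the image of $x_v$. Choose an auxiliary level such that the splitting factors through $\Delta'$. We seek a global class equal to $\bar x_v$ on $\Sigma=S$ which, at every other place, is unramified or of the admissible form $\chi h$. Such local classes lift to admissible points of $E$, so this will give a suitable partial solution.

Suppose that $A$ has exponent $\ell\neq p$. Make $x$ orthogonal to the classes $b_F$ and to $H^1(\Delta',\hat A)\cup\iota$, and enlarge $\Sigma=S$ so that $x$ is unramified outside it. By Poitou--Tate duality, the obstruction to finding $a^0$ equal to $\bar x_v$ on $\Sigma$ and unramified outside $\Sigma\cup P$ is the pairing with the classes of $H^1(\pi_\Sigma,\hat A)$ that vanish on $P$. This group is finite. By Chebotarev's theorem we can choose $P$, split in $M$, so that all these classes lie in $H^1(\Delta',\hat A)$. Hence $a^0$ exists, and Proposition \ref{tame}(a) provides the required class.

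Suppose that $A$ has exponent $p$. Make $x$ orthogonal to the finite group $\Hom_\Gamma(A,\Lambda')\cup\iota$, enlarge $\Sigma=S$ as before, and choose distinct places $v_h\notin\Sigma$ split in $M$. Let $\mathcal L$ be the group of adelic classes which are zero on $\Sigma$, of the form $\chi h$ with $\chi(\Lambda')=0$ at $v_h$, and unramified elsewhere. By \eqref{separate}, an element of $H^1(K,\hat A)=\Hom_\Gamma(A,\nu)$ orthogonal to $\mathcal L$ takes values in $\Lambda'$. It is therefore orthogonal to $\bar x$. As $\mathcal L$ is open, duality gives $\bar x\in H^1(K,A)+\mathcal L$, as required.

\paragraph*{Step 3: Correction of the linear invariants} A suitable $z$ gives a new splitting $\bar\cE=A\rtimes\Gamma$. At a high level, $\bar\omega_\beta$ becomes trivial on $\Delta'$ and defines a class $\Omega_{\beta,z}\in H^3(\Pi,\Delta';\D')$. Take $\Sigma\supset S$ so large that $z$ is unramified outside it. An admissible framed class $a$ gives a suitable partial solution $z+a$ as follows. We twist $\bar y$ by $a$, transport the local points on $\Sigma$ by the framing, and choose admissible lifts elsewhere. Then
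\begin{equation}\label{variation}
\Phi_\beta(z+a)=\Phi_\beta(z)+\CS_{\Omega_{\beta,z}}(a).
\end{equation}
Indeed, $\Phi_\beta(z+a)$ and the last term are traces of the same cocycle. The two systems of trivializations agree outside $\Sigma$ by \eqref{canonical}. On $\Sigma$ they differ by classes independent of $a$, whose sum is found by taking $a=0$.

Let $R_1\supset R_0$ be the subgroup on which the class of $\bar\omega_\beta$ in $H^3(\bar\cE,\T)$ has the form $\theta\cup\iota$. This is a step of the Hochschild--Serre filtration, so it is independent of the splitting. By \eqref{variation}, the framed classes with $P=\emptyset$ change $\Phi|_{R_1}$ by a group of characters of $R_1/R_0$. By Lemma \ref{linear}(a), every character occurs. We may therefore assume that $\Phi(z)$ vanishes on $R_1$.

\paragraph*{Step 4: End of the proof when $A$ has exponent $p$} Commutators identify $H^2(A,\nu)$ with the alternating forms into $\nu$. So $\beta\in R_1$ if and only if the form $u$ of $\Omega_{\beta,z}$ is zero. Put $q_\beta(\chi)=\CS_{\Omega_{\beta,z}}(a_\chi)$ for $\chi\in Y$. By Proposition \ref{wild}, $q_\beta$ is additive for $\beta\in R_1$, and these finitely many functions vanish on a subgroup $Y'$ of finite index. For $\beta\notin R_1$, the function $q_\beta$ is quadratic and its bilinear form has infinite rank on $Y'$.

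Choose a finitely generated $Y''\subset Y'$ on which all these ranks are at least $\rho$. The $q_\beta$ factor through a finite quotient of $Y''$. On that quotient, the average of $\ee(\Phi_\beta(z+a_\chi))$ has absolute value at most $p^{-\rho/2}$ for $\beta\notin R_1$. Summing over $R/R_1$, we see that for large $\rho$ some $\chi$ satisfies $\Phi(z+a_\chi)=0$.

\paragraph*{Step 5: End of the proof when $A$ has exponent $\ell\neq p$} Here $R/R_0$ is an $\ell$-group, so only $\ell$-primary components matter. Let $R_2\supset R_1$ be the subgroup on which $\bar\omega_\beta$ vanishes in $H^3(\langle h\rangle,\mu)$ for all $h\in A$.

Suppose that a partial solution has a tame component $g^\chi$, where $g$ lifts $h\neq0$. We may replace $\chi$ by $\chi+\ell\psi$, with $\psi$ unramified, without changing $\bar y$. On $\langle h\rangle$ the class of $\bar\omega_\beta$ is $\xi\cup\partial$, where $\xi\in\Hom(\langle h\rangle,\mu_\ell)$ and $\partial\in H^2(\langle h\rangle,\F_\ell)$ is the class of $\Z/\ell^2$. The character $\chi\bmod\ell^2$ trivializes $\partial$, and the replacement alters this trivialization by $\psi$. So $\Phi_\beta$ changes by $\pm\inv_v(\xi(\chi h)\cup\psi)$. This is non-zero for some $\psi$ exactly when $\xi\neq0$. If there is such a place for every $h$, we can thus add to $\Phi$ any character of $R/R_2$. Proposition \ref{tame}(a) will supply these places, so it remains to kill $\Phi$ on $R_2$.

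Let $s$ be a large integer. Apply Proposition \ref{tame} $s$ times with $a^0=0$, enlarging $\Sigma$ each time. We obtain $a_1,\dots,a_s$ with pairwise disjoint ramification. Put $z_i=z+a_i$. Raise the auxiliary level and enlarge $\Sigma$ to accommodate all the $z_i$, and apply the proposition once more to obtain a family $\mathcal F$. By part (b), $\Phi(z_i+a)$ vanishes on $R_1$ for all $i$ and all $a\in\mathcal F$. For $\beta\in R_2\smallsetminus R_1$, let $m_\beta$ be the average of $\ee(\Phi_\beta(z_i+a))$ over the pairs $(i,a)$.

We use the following consequence of the spectral sequence. Suppose that a class in $H^3(A\rtimes\Gamma,\mu)$ vanishes on $A$ and is not of the form $\theta\cup\iota$. Then at a high level it lifts to some $\Omega\in\mathcal H$, and $u_\Omega$ is not a coboundary. So Proposition \ref{tame}(c) applies to it. In particular, if $\bar\omega_\beta$ vanishes in $H^3(A,\mu)$, then $|m_\beta|\leq\varepsilon$.

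Suppose that $\bar\omega_\beta$ does not vanish on $A$. By the K\"unneth formula, $H_3(A,\Z)$ is generated by the images of $H_3$ of cyclic subgroups and of maps $\Z^3\to A$; the Tor terms are reached by diagonal cyclic subgroups. Since $\beta\in R_2$, the class $\bar\omega_\beta$ is non-zero on the $3$-cycle defined by some triple $(h,h',h'')$. For $i\neq i'$, choose $\tau$ in an inertia group, at a place split in the earlier auxiliary field, with $a_i(\tau)=h$ and $a_{i'}(\tau)=0$. It acts trivially on $A$ and on $\mu_{\ell^\infty}$. The class $\Omega_{\beta,z_i}-\Omega_{\beta,z_{i'}}$ vanishes on $A$, and it is non-zero on the commuting triple $(\tau,h',h'')$ of $A\rtimes\Gamma$. Every class $\theta\cup\iota$ vanishes on this triple, because $H^2(\Z,\hat A)=0$. So Proposition \ref{tame}(c) applies to the difference. By \eqref{variation} and Cauchy--Schwarz,
\[|m_\beta|^2\leq\frac1{|\mathcal F|}\sum_{a\in\mathcal F}\Bigl|\frac1s\sum_i\ee(\Phi_\beta(z_i+a))\Bigr|^2\leq\frac1s+\varepsilon.\]

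The proportion of pairs $(i,a)$ for which $\Phi(z_i+a)$ vanishes on $R_2$ is the average of the $m_\beta$ over $R_2/R_1$, where $m_0=1$. It is positive for $s$ large and $\varepsilon$ small. This completes the proof.
\end{proof}

\section{The Hasse principle and weak approximation for solvable stabilizers}\label{hasse}
A \emph{gerbe} will mean an fppf gerbe $\cG$ over $K$ with affine automorphism groups of finite type. Its \emph{band} $G$ is the automorphism group of a geometric object. The sets $\cG(K_v)$ of isomorphism classes carry topologies for which morphisms are continuous and smooth morphisms are open \cite[\S2]{CesTop}. One can divide $\cG$ by a normal subgroup of its inertia. The quotient map is smooth, and its fibres over $K$-points are gerbes.

The abelianization $G^\ab$ descends to a $K$-group. Let $G^\mult$ be its largest $K$-quotient of multiplicative type, and $\cG^\mult$ the corresponding quotient of $\cG$. The characters of $G^\mult$ are those of $G^\ab$ \emph{defined over $K^s$}. There may be more over $\bar K$.

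\begin{defi}
A smooth morphism $f:\mathcal X\to\mathcal Y$ \emph{reflects approximation} if the following holds for every finite set $S$ containing the archimedean places and all open sets $V_v\subset\mathcal X(K_v)$, $v\in S$. If $\mathcal Y(K)$ meets $\prod_Sf(V_v)$, then $\mathcal X(K)$ meets $\prod_SV_v$.
\end{defi}

This property is stable under composition. It holds if, in each fibre over a $K$-point, the $K$-points are dense in the product of the $K_v$-points for every such $S$.

\begin{pro}\label{connected}
If the band $G$ of $\cG$ is connected and solvable, then $\cG\to\cG^\mult$ reflects approximation.
\end{pro}

\begin{proof}
We use Noetherian induction on the band, and assume $G\neq1$.

\paragraph*{Step 1: A commutative quotient} The group $G^\ab$ has a quotient $H\neq1$, with connected kernel, which is a torus, $\Ga$, or a simple infinitesimal group. This is clear if $p=0$ or if $G^\ab$ is finite. Otherwise, its image under a high power of Frobenius is the product of a torus and a split unipotent group. A simple infinitesimal $H$ is either $\alpha_p$ or of multiplicative type with simple character module.

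Let $N$ be the kernel of $G\to H$, and let $\bar\cG$ be the quotient of $\cG$ by $N$. The group $N/[G,N]$ descends to $K$. Let $Z$ be its largest $K$-quotient of multiplicative type. We obtain
\[\cG\to\cG'\to\bar\cG,\]
where the band $J$ of $\cG'$ is a central extension of $H$ by $Z$, and $J^\mult=G^\mult$. The group $J$ is commutative. Indeed, $J$ is of multiplicative type if $H$ is, and $J=Z\times\Ga$ if $H=\Ga$. For $H=\alpha_p$, use that every central extension of a group scheme of prime order by $\Gm$ is commutative \cite[\S23, Lemma 1]{Mum}.

We claim that $\cG'\to\cG^\mult$ reflects approximation. The kernel $J_1$ of $J\to J^\mult$ is $\Ga$ or finite, and only the finite case needs proof. Commutative extensions of $J^\mult$ by $\Gm$ split over $K^s$, so $\hat J_1(K^s)=0$. Since $K_v/K$ is separable, any $K_v$-point of a finite $K$-scheme is defined over a finite separable extension of $K$. Hence $\hat J_1(K_v)=0$. Moreover, a $\hat J_1$-torsor with a point over one completion has exactly one $K^s$-point, so it is trivial. By duality, $H^2(K,J_1)=0$ and $H^1(K,J_1)$ is dense in $\prod_SH^1(K_v,J_1)$. This proves the claim.

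\paragraph*{Step 2: The characters of a fibre} For $\bar y\in\bar\cG(K)$, let $\cG_{\bar y}$ be the fibre, and let $X_{\bar y}$ be the group of characters over $K^s$ of its abelianized band. This group contains $\hat Z$, which is its subgroup of characters invariant under the group scheme $H$. Call $\bar y$ \emph{generic} if $X_{\bar y}=\hat Z$, that is, if $(\cG_{\bar y})^\mult=\cG'_{\bar y}$. If $H$ is smooth, it acts trivially on characters, so every $\bar y$ is generic.

Let $H$ be infinitesimal. We show that only finitely many $\bar y$ are not generic. Any two objects of $\bar\cG$ are uniquely isomorphic over $\bar K$. So all the $X_{\bar y}$ lie in the finitely generated group $X^*$ of characters of $N$ over $\bar K$. For $\lambda\in X^*$, a high $p$-power of $\lambda$ is $H$-invariant and defined over $K^s$. Hence $X^*/\hat Z$ is finite.

Suppose that $\lambda\notin\hat Z$ lies in both $X_{\bar y}$ and $X_{\bar y'}$. The isomorphisms $\bar y\to\bar y'$ which respect $\lambda$ form a non-empty closed subscheme over $K^s$. It reduces the $H$-torsor $\mathrm{Isom}(\bar y,\bar y')$ to the stabilizer of $\lambda$, a proper subgroup of $H_{K^s}$. If $H=\alpha_p$, the torsor has a $K^s$-point and is trivial. If $H$ is multiplicative, the class of the torsor is a $\Gamma$-homomorphism $\hat H\to K^{s*}/p$ with non-zero kernel, so it is zero by simplicity. In both cases $\bar y=\bar y'$. Each non-zero element of $X^*/\hat Z$ therefore occurs for at most one $\bar y$.

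\paragraph*{Step 3: Choice of a generic fibre} Suppose that $\cG^\mult(K)$ meets the image of $\prod_SV_v$. By Step 1, some $y'\in\cG'(K)$ lies in the image of $\prod_SV_v$. We claim that its image $\bar y$ can be chosen generic. We may assume $H$ infinitesimal.

Take $v_1\notin S$ split in a Galois splitting field $F$ of $G^\mult$. Weak approximation in $F^*$ and corestriction give classes in $H^1(K,G^\mult)$ close to zero on $S$ and close to any given class at $v_1$. By Step 1 for $S\cup\{v_1\}$, we may thus choose $y'$ in any non-empty open subset of $\cG'(K_{v_1})$. The image of $\cG'(K_{v_1})$ in $\bar\cG(K_{v_1})$ is open. The latter space is homeomorphic to $K_{v_1}/K_{v_1}^p$ or to a power of $K_{v_1}^*/p$, so it is Hausdorff without isolated points. Infinitely many $\bar y$ therefore occur, and one of them is generic.

For this $\bar y$, the point $y'$ is a $K$-point of $(\cG_{\bar y})^\mult$. It lies in the image of the open sets that the $V_v$ induce on $\cG_{\bar y}$. The band of $\cG_{\bar y}$ is the connected proper subgroup $N$, so the induction hypothesis applies.
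\end{proof}

We now apply Theorem \ref{main}. Let $\bar\cG$ be a gerbe with finite \'etale solvable band $G$, corresponding to an extension $\cE$ of $\Gamma$ by $G$. Let $T$ be a torus over $\bar\cG$, given by an $\cE$-lattice $\hat T$, and let $\cG_T\to\bar\cG$ be a gerbe banded by $T$.

\begin{pro}\label{torus}
Assume that $\cG_T(K_v)\neq\emptyset$ for all $v$. There is a finite subgroup $B_0\subset\Br\cG_T$, vanishing on $\cG_T(K_v)$ for almost all $v$, such that every family of local points orthogonal to $B_0$ agrees with a $K$-point on any given finite set of places. The $p$-primary part of $B_0$ vanishes over $K^s$.
\end{pro}

\begin{proof}
The gerbe has a class in $H^2(\cE,T(K^s))=H^2(\cE,\Hom(\hat T,\T))$. At a suitable level, $E$ acts on $\hat T$ and this class is represented by some $e\in Z^2(E,\Hom(\hat T,\D))$ whose tame component is killed by $m/n^2$. Let $\xi_1,\dots,\xi_r$ be cocycles representing the finite group $H^1(E,\hat T)$, and put $\omega_i=\xi_i\cup e$.

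\paragraph*{Step 1: Local points} A $K_v$-point of $\cG_T$ is represented by a local solution $x_v$ and a trivialization $t_v$ of $x_v^*e$. It gives a local point of $(E,\omega)$, with $c_{v,i}=-x_v^*\xi_i\cup t_v$. In the same way, the tautological trivialization of $e$ on $\cG_T$ turns each Brauer class of $(E,\omega)$ into an element of the torsion group $\Br\cG_T$, with the same values.

Every admissible point comes from $\cG_T(K_v)$. For an unramified point, take the integral trivialization $t_v$. Otherwise we may assume that $\chi:\Gamma_v\to C$ is surjective: in the wild case $\Lambda$ is divisible, so dividing $\chi$ by a power of $p$ preserves the condition $\chi(\Lambda)=0$. Then $H^i(C,\hat T)=H^i(K_v,\hat T)$ for $i=0,1$. By \eqref{canonical}, $x_v^*e$ is orthogonal to $H^0(K_v,\hat T)$, so it has a trivialization $t_v$ by local duality for tori. For $\xi\in H^1(C,\hat T)$, let $c(\xi)$ be the admissible trivialization of $\xi\cup e$. The map $\xi\mapsto\inv_v(c(\xi)+\xi\cup t_v)$ is a character of $H^1(K_v,\hat T)$. By local duality again, we can kill it by changing $t_v$.

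\paragraph*{Step 2: Application of the main theorem} Choose finitely many generators of $B(E,\omega)$ modulo constants. They generate a finite subgroup $B_1\subset\Br\cG_T$. Let $B_0\subset B_1$ consist of the classes which vanish on $\cG_T(K_v)$ for almost all $v$.

Take a family orthogonal to $B_0$ and a large finite set $S$, and replace the components outside $S$ by unramified admissible ones. Apply Lemma \ref{formal}, with $\mathcal A_v$ the set of points coming from $\cG_T(K_v)$. It makes the family orthogonal to $B(E,\omega)$ without changing it on $S$. After enlarging $S$, Theorem \ref{main} gives a global point $(y,c)$. By Step 1, each of its localizations comes from some $t_v$, which is the given one for $v\in S$ and is integral for almost all $v$.

The $t_v$ trivialize $y^*e$ adelically. They define a class in $H^1(K,\Hom(\hat T_y,\mathbf C))$, where $\mathbf C$ is the id\`ele class module and $\hat T_y$ is the twisted lattice. By Tate--Nakayama duality \cite[I.4]{Milne}, this group is dual to $H^1(K,\hat T_y)$. Since $y$ is surjective, $H^1(K,\hat T_y)=H^1(E,\hat T)$. The pairing of our class with $\xi_i$ is $\pm\sum_v\inv_v(c_{v,i}-c_i)=0$. So the class is zero, and the $t_v$ come from a global trivialization of $y^*e$. This is the required $K$-point.

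\paragraph*{Step 3: The $p$-primary classes} Let $b\in B_0$ have $p$-power order. Let $G_p$ be a Sylow $p$-subgroup of $G$, and let $\cG_p$ be the preimage of $BG_p$ in $\cG_T$ over $K^s$. By corestriction, it suffices to show that $b$ vanishes on $\cG_p$. The Leray spectral sequence gives an exact sequence
\[\hat T^{G_p}\xrightarrow{\ \cup e\ }H^2(G_p,K^{s*})=\Hom(G_p,\nu)\to\Br\cG_p\to H^1(G_p,\hat T).\]
Let $W$ be the finite image of the first map. Choose a place $v$, split in a large field, such that $b$ vanishes on $\cG_T(K_v)$. By local duality, a surjection $x:\Gamma_v\to G_p$ lifts to $\cG_T$ exactly when its abelianization is orthogonal to $W$.

Every character of a finite subgroup of $\Hom(G_p,\nu(K_v))$ comes from such a surjection. Indeed, it comes from a coset of finite index in $\Hom(K_v^*,G_p^\ab)\cong\bigoplus_{\mathbb N}G_p^\ab$. This coset contains surjections, and these lift to surjections onto $G_p$ because $\mathrm{cd}_p\,\Gamma_v=1$.

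Take a surjection $x$ orthogonal to $W$. As $b$ vanishes on the fibre over $x$, local duality shows that its image in $H^1(K_v,\hat T_x)=H^1(G_p,\hat T)$ is zero. So $b$ comes from some $\eta\in\Hom(G_p,\nu)$. Changing $v$ if necessary, we may assume that this holds over $K_v$. Then $\eta$ is orthogonal to every surjection orthogonal to $W$. Hence $\eta\in W$, and $b$ vanishes on $\cG_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
We may assume that $X$ has points everywhere locally. The ambient group is a quotient of $G'=G^{\mathrm{sc}}\times Q$, with $G^{\mathrm{sc}}$ semisimple simply connected and $Q$ a quasi-trivial torus, by a central subgroup of multiplicative type. Replacing it by $G'$ replaces $\bar G$ by a central extension. This preserves the hypothesis, since such extensions split over simply connected groups. We construct smooth morphisms
\[X\to\cG=[X/G']\to\cG_1\to\cG_2\to\cG_T,\]
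each of which reflects approximation.

The fibres of the first are $G'$-torsors. By the theorems of Kneser, Harder and Chernousov, these have a $K$-point as soon as they have real points, and they satisfy weak approximation.

Let $\cG_1$ be the quotient of $\cG$ by the last term $D$ of the derived series. A gerbe with semisimple band is neutral as soon as it is neutral at the real places, and for a semisimple $K$-group $D$ the map $H^1(K,D)\to\prod_SH^1(K_v,D)$ is surjective. For number fields these facts follow from \cite{Bor96}. For function fields, the first is a theorem of Douai (cf.\ \cite[proof of Proposition 3.2]{Bor15}), and the second is \cite[Theorem 4.1]{DH} applied to $\mathrm{SL}_N/D$. So $\cG\to\cG_1$ reflects approximation.

The band of $\cG_1$ is solvable. Let $\bar\cG$ be the quotient of $\cG_1$ by its identity component. The abelianization of that component is a group scheme over $\bar\cG$. Let $Z$ be its largest quotient of multiplicative type, and let $\cG_2\to\bar\cG$ be the resulting $Z$-gerbe. Proposition \ref{connected}, applied to the fibres over $\bar\cG(K)$, shows that $\cG_1\to\cG_2$ reflects approximation.

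Finally, by \cite[Lemma 0.6]{CTS} there is an exact sequence $1\to Z\to T\to Q'\to1$ over $\bar\cG$, where $T$ is a torus and $\hat Q'$ is a permutation lattice. Let $\cG_T$ be the induced $T$-gerbe. The fibres of $\cG_2\to\cG_T$ are torsors under quasi-trivial tori, so this morphism reflects approximation.

Let $B$ be the pull-back to $X$ of the group $B_0$ of Proposition \ref{torus}. It satisfies (a) and (b). If a family of local points of $X$ is orthogonal to $B$, its image agrees on any finite set with a point of $\cG_T(K)$. The family therefore lies in the closure of $X(K)$. The reverse inclusion follows from reciprocity and (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{constant}]
Let $k$ be the constant field. The morphism $X\to\cG_T$ can be constructed over $k$. As $T(\bar k)$ is torsion of order prime to $p$, we may take for $L$ a constant extension, and $\Lambda=0$. By Lemma \ref{level}, the group $B(E,\omega)$ is generated modulo constants by classes $(j,\eta_0+\gamma)$. Since $H^3(k,\mu)=0$, we may choose $\gamma$ inflated from $\Gamma_k$. Thus we may assume that the elements of $B$ are defined over $k$.

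Let $b\in B$ and $x_v\in X(K_v)$. For every large $d$, the unramified extension of $K_v$ of degree $d$ is $k$-isomorphic to $K_{v'}$, for a place $v'$ at which $b$ vanishes identically. Hence $d\cdot\inv_vb(x_v)=0$ for all large $d$, so $b(x_v)=0$. Every family is therefore orthogonal to $B$, and Theorem \ref{intro}(c) applies.
\end{proof}

\end{document}
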